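# Sharp spectral multipliers and the pointwise Weyl law on contact and fat sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be any sub-Laplacian on a closed contact manifold of dimension $d$, or more generally on a closed manifold with a fat distribution. We prove the Mihlin–Hörmander multiplier theorem for $P$ with the optimal threshold $d/2$. We also prove a pointwise Weyl law whose remainder is optimal, up to a logarithm in the contact case. On contact 3-manifolds, Barilari's curvature coefficient appears as the second term of the Riesz means of arbitrarily small positive order. The proofs use commutator estimates and require no symmetry, normal form or parametrix.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d$ with a smooth positive measure $\mathrm{vol}$. Let $D\subset TM$ be a subbundle of rank $r$ and corank $m=d-r\ge1$, with a smooth metric. Let $P=-\operatorname{div}\nabla_D$ be the sub-Laplacian, with eigenvalues $\lambda_j$ and orthonormal eigenfunctions $\varphi_j$.

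Throughout, $D$ is **fat** (strongly bracket generating): for each nonzero $\xi\in D_q^\perp$, the form $(X,Y)\mapsto\xi([X,Y])$ is nondegenerate on $D_q$. For $m=1$ this says that $D$ is contact. Quaternionic and holomorphic contact structures are examples with $m>1$. No compatibility between $D$, the metric and the measure is assumed.

For $0\ne X\in D_q$, the map $[X,\cdot]:D_q\to T_qM/D_q$ is onto and kills $X$. Hence $m<r$, the step is two, and the Hausdorff dimension is $Q=r+2m$. The heat kernel satisfies [BA]
$$e^{-tP}(q,q)=t^{-Q/2}\big(a_0(q)+a_1(q)t+O(t^2)\big).\tag{1}$$
On a contact 3-manifold with its Popp measure, Barilari [Ba] found $a_0=1/16$ and $a_1=\kappa/16$. Here we normalize the curvature invariant $\kappa$ to equal $1$ on the unit sphere of $\mathbb C^2$.

The expansion (1) describes averages over spectral windows of length comparable to $\lambda$. Riemannian spectral theory goes much further, through Hörmander's theorem on the spectral function [Hö] and the sharp multiplier theorem of Seeger and Sogge [SS]. We prove the counterparts of both.

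**Theorem A.** *Let $s>d/2$ and $0\neq\eta\in C_c^\infty((0,\infty))$.*

1. *If $\operatorname{supp}F\subset[1/2,2]$, then $\sup_{\lambda>0}\|F(P/\lambda)\|_{L^1\to L^1}\le C\|F\|_{H^s}$.*
2. *If $F$ is a bounded Borel function with $\sup_{t>0}\|\eta F(t\,\cdot)\|_{H^s}<\infty$, then $F(P)$ is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$.*
3. *For $\alpha>(d-1)/2$, the Bochner–Riesz means $(1-P/\lambda)_+^\alpha$ are uniformly bounded on $L^p$ for $1\le p\le\infty$.*

By Martini, Müller and Nicolussi Golo [MMN], the threshold $d/2$ cannot be lowered on any such manifold.

For the second theorem, put
$$e_\alpha(\lambda,q)=\sum_{\lambda_j\le\lambda}(1-\lambda_j/\lambda)^\alpha|\varphi_j(q)|^2 .$$

**Theorem B.** *Let $0\le\alpha<1$. Uniformly in $q\in M$ and $\lambda\ge2$,*
$$e_\alpha(\lambda,q)=\sum_{l=0}^1\frac{\Gamma(\alpha+1)\,a_l(q)}{\Gamma(\alpha+1+Q/2-l)}\,\lambda^{Q/2-l}+O(\mathcal R),$$
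*where*
$$\mathcal R=\begin{cases}\lambda^{(d-1)/2}\log\lambda,& m=1,\ \alpha=0,\\ \lambda^{(d-1-\alpha)/2},& m=1,\ \alpha>0,\\ \lambda^{Q/2-1-\alpha},& m\ge2.\end{cases}$$

On a contact manifold the main term is thus governed by the Hausdorff dimension, while the remainder has Hörmander's exponent for the *topological* dimension. In Barilari's setting,
$$e_0(\lambda,q)=\frac{\lambda^2}{32}+O(\lambda\log\lambda),$$
$$e_\alpha(\lambda,q)=\frac{\lambda^2}{16(\alpha+1)(\alpha+2)}+\frac{\kappa(q)\,\lambda}{16(\alpha+1)}+O(\lambda^{1-\alpha/2})\qquad(0<\alpha<1).$$
Taking jumps of $e_0$ and interpolating with $L^2$ gives, on every contact manifold of dimension $2n+1$,
$$\|\varphi_j\|_{L^p}\le C(\lambda_j^{\,n}\log\lambda_j)^{1/2-1/p}\qquad(2\le p\le\infty,\ \lambda_j\ge2).\tag{2}$$

Section 7 shows that the powers of $\lambda$ in (2), and in Theorem B for $\alpha=0$, cannot be improved in general. It also shows that $\log\lambda$ cannot be replaced by $o(\log\log\lambda)$ in Theorem B. We do not determine the optimal logarithmic factor.

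### Previous results

*Multipliers.* On a general manifold of this class, heat kernel methods give the threshold $Q/2$, with an $L^\infty$-Sobolev norm [DOS]. The threshold $d/2$ was discovered on Heisenberg and related groups by Müller–Stein [MS] and Hebisch [He]. It has since been proved for other special operators, including those on $SU(2)$ and on complex and quaternionic spheres [CS, CKS, ACMM], classes of Grushin operators [DaM], and the Engel group [HY]. These proofs use symmetry or separation of variables. Martini and Müller [MM] developed a Fourier integral approach on Métivier groups. They name small local perturbations of the Heisenberg sub-Laplacian, and arbitrary compact Heisenberg manifolds, as cases still to be reached.

*Spectral asymptotics.* The leading term is due to Métivier [Mé] and Menikoff–Sjöstrand [MeS]; see [CHT] for singular structures. Wave trace methods give the remainder $O(\lambda^{(Q-1)/2})$ for the counting function in the 3D contact case [Me1, CdV] and in the non-fat 4D quasi-contact case [Sa]. Better remainders on Heisenberg nilmanifolds follow from the explicit spectrum [St]. Ivrii [Iv] treats the counting function of maximally hypoelliptic operators with symplectic characteristic manifold by operator-valued symbols, so we claim no priority for the integrated $\alpha=0$ case of Theorem B.

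To our knowledge, Theorem A and the pointwise estimates of Theorem B are new even for contact 3-manifolds.

### Method

At energy $\lambda$, the relevant frequencies $1/h$ range from $\sqrt\lambda$ to $\lambda$. Geodesics with frequency $1/h$ spiral, with radius about $h\sqrt\lambda$, around a slowly moving centre. We use symbols that measure the position of this centre. Their commutators with $P$ are small enough to control $e^{-i\tau P/\lambda}$ for $|\tau|\le c/h$. Proposition 5 shows that during this time a wave issued from $q$ stays close to $q$ but does not refocus there. Both theorems follow.

## 2. Preliminaries

Write $P=\sum X_j^*X_j$ with finitely many horizontal vector fields. Given $q_0$, we may arrange that near $q_0$ the first $r$ form an orthonormal frame and the others vanish. Products of these fields are denoted $X_I$.

We write $\operatorname{dist}$ for the Carnot–Carathéodory distance, $|q'-q|$ for the distance in a fixed Euclidean embedding of $M$, and $\|\cdot\|$ for the $L^2$ norm.

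The parameters
$$\lambda=\mu^2\ge1,\qquad 0<h\le1,\qquad q\in M$$
are independent, and **all estimates are uniform in them**. Symbols that depend on $q$ range over bounded subsets of $C_c^\infty$. The integer $N$ is arbitrary, and constants may depend on it. Put $P_\lambda=P/\lambda$ and $\langle\tau\rangle=(1+\tau^2)^{1/2}$.

We use the following known facts.

**(F1)** One has $\|X_Iu\|\lesssim\|(1+P)^{|I|/2}u\|$ [RS].

**(F2)** Let $P'$ range over a compact smooth family of operators $\sum Y_j^*Y_j$ on a closed manifold, satisfying Hörmander's condition in step two. For some $\gamma>0$ and every $s$, the maps $(1+P')^{-1}:H^s\to H^{s+\gamma}$ are uniformly bounded. This is the subelliptic estimate, whose proof [Ko] is uniform in parameters.

**(F3)** The wave equation has finite propagation speed [Me2]. Balls of radius $R$ have volume $\asymp\min(R,1)^Q$ [NSW], and the heat kernel has Gaussian upper bounds [JS]. Consequently [DOS, Lemma 4.3], for $F$ supported in $[1/4,4]$,
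$$\|(1+\mu\operatorname{dist}(\cdot,q))^NF(P_\lambda)\delta_q\|\lesssim\mu^{Q/2}\|F\|_{C^{N+1}}.$$

**(F4)** An $L^2$-bounded operator $T$ is of weak type $(1,1)$ if the kernels $k_t$ of $T(1-e^{-tP})$ satisfy [DM]
$$\sup_{t,q}\int_{\operatorname{dist}(q',q)\ge\sqrt t}|k_t(q',q)|\,dq'<\infty.$$

We also use the standard semiclassical calculus [Zw]. Let $\Psi$ be the algebra of operators $\operatorname{Op}_h(a)+O(h^\infty)$, where $a$ has an expansion in powers of $h$ and is supported in a fixed compact subset of $T^*M$. The remainders $O(h^\infty)$ are smoothing. Write $\sigma(A)$ for the principal symbol and $\operatorname{WF}(A)$ for the microsupport. If $\sigma(A)=0$, then $A\in h\Psi$.

If $X$ is a vector field and $p(\xi)=\xi(X)$, then $\frac hiXA$ and $[X,A]$ lie in $\Psi$. Their symbols are $p\,\sigma(A)$ and $\{p,\sigma(A)\}$.

Let $\mathcal D^l$ consist of finite sums of operators $SX_I$ with $|I|\le l$ and $S\in C^\infty(M)+\Psi$. These spaces are closed under adjoints, and $\mathcal D^k\mathcal D^l\subset\mathcal D^{k+l}$. Every vector field lies in $\mathcal D^2$.

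For $k\in\mathbb Z$, let $\mathcal H^k$ have the norm $\|u\|_k=\|(1+P_\lambda)^{k/2}u\|$. By (F1), $\|u\|_k\asymp\sum_{|I|\le k}\mu^{-|I|}\|X_Iu\|$ for $k\ge0$. Hence
$$\|Tu\|_k\lesssim\mu^l\|u\|_{k+l}\qquad(T\in\mathcal D^l,\ k\in\mathbb Z).\tag{3}$$
Indeed, for $l\le1$ this is immediate when $k\ge0$ and follows by duality when $k<0$. The general case follows by composition.

*Coordinates at $q$* will mean coordinates $(x,z)\in\mathbb R^r\times\mathbb R^m$ centred at $q$, in which $D_q=\{dz=0\}$ and $\mathrm{vol}$ is Lebesgue measure. Locally they can be chosen to depend smoothly on $q$.

Define
$$\overline W=\mu^{r/2}h^{-m/2},\qquad\omega=\min\{1,\ h\mu^2,\ (h\mu)^{-1}\},\qquad W=\overline W\omega^d.$$

**Lemma 1.** *Let $A\in\Psi$.*

1. *$\|\delta_q\|_{-2d}\lesssim\mu^{Q/2}$ and $\|A\delta_q\|_{-2d}\lesssim\overline W$.*
2. *If $\operatorname{WF}(A)$ misses the zero section and $f\in C_c^\infty((0,\infty))$, then $\|f(P_\lambda)A\delta_q\|\lesssim\overline W\omega^N$.*
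3. *If $J\in\Psi$ and $\sigma(J)=0$ on $T_q^*M$, then $JA\delta_q=hA'\delta_q$ for some $A'\in\Psi$.*

*Proof.* (1) In coordinates at $q$, the bundle $D$ has a frame $\tilde X_i=\partial_{x_i}+\sum_a b_{ia}\partial_{z_a}$ with $b_{ia}(0)=0$. Suppose $\mu^{-2}\le h\le\mu^{-1}$, and substitute $(x,z)=(x'/\mu,hz')$. On a fixed small cube in $(x',z')$, the fields $\mu^{-1}\tilde X_i$ and $h\partial_{z_a}$ form a frame whose matrix is unipotent and bounded in $C^\infty$. Sobolev embedding gives
$$|w(q)|\lesssim\overline W\sum\|\mathcal Zw\|,$$
where $\mathcal Z$ runs over products of at most $d$ of these fields, cut off to the chart.

Take $w=A^*v$. Each factor $h\partial_{z_a}$ is absorbed into $\Psi$, so $\mathcal ZA^*\in\mu^{-l}\mathcal D^l$, where $l$ is the number of horizontal factors. By (3) and duality, $\|A\delta_q\|_{-d}\lesssim\overline W$.

Taking instead $w=v$ and $h=\mu^{-2}$, and using $\partial_{z_a}\in\mathcal D^2$, gives $\|\delta_q\|_{-2d}\lesssim\mu^{Q/2}$. This also handles $A\delta_q$ for $h<\mu^{-2}$, where $\mu^{Q/2}\le\overline W$. For $h>\mu^{-1}$, use $\|A\delta_q\|\lesssim h^{-d/2}\le\overline W$.

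(2) Since $(h^2P)^NA\in\Psi$, the identity
$$f(P_\lambda)A=(h\mu)^{-2N}f(P_\lambda)P_\lambda^{-N}(h^2P)^NA$$
gains the factor $(h\mu)^{-2N}$. Next let $\Delta\ge0$ be a Riemannian Laplacian, so that $\Delta\in\mathcal D^4$. By ellipticity, $A=(h^2\Delta)^NA_N+O(h^\infty)$ with $A_N\in\Psi$. By (3), this gains $(h\mu^2)^{2N}$.

(3) Write $\sigma(JA)=\sum b_ix_i$, where $x_i\in C^\infty(M)$ vanish at $q$. Then $JA=\sum\operatorname{Op}_h(b_i)x_i+hA'$, and $x_i\delta_q=0$. ∎

## 3. Adapted symbols

Put $p_j(\xi)=\xi(X_j)$ and $\Sigma=D^\perp$. Then $\{p_j,p_k\}=\xi([X_j,X_k])$, and $\{p_j,z\}=X_jz$ for $z\in C^\infty(M)$. Every symbol vanishing on $\Sigma$ has the form $\sum b_kp_k$. Therefore
$$A\in\Psi,\quad\sigma(A)|_\Sigma=0\quad\Longrightarrow\quad A\in h\mathcal D^1.\tag{4}$$

Call a real symbol $a$ **adapted** if $\{p_j,a\}=0$ on $\Sigma$ for all $j$. Call $V\in\Psi$ adapted if it is self-adjoint and $\sigma(V)$ is adapted. We write $\operatorname{ad}_GT=[G,T]$.

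**Lemma 2.** *Let $V$ be adapted and $G=V/h$. Then $\operatorname{ad}_G\mathcal D^k\subset\mathcal D^k$. For $f\in C_c^\infty(\mathbb R)$ and all $k,l\ge0$, the operator $\operatorname{ad}_G^lf(P_\lambda):\mathcal H^{-k}\to\mathcal H^k$ is uniformly bounded.*

*Proof.* We have $[G,S]\in\Psi$ for $S\in C^\infty(M)+\Psi$, and $[G,X_j]\in\mathcal D^1$ by (4). This proves the first assertion.

Let $R=(1+P_\lambda)^{-1}$. From $[G,R]=-R[G,P_\lambda]R$ and (3), every $\operatorname{ad}_G^lR$ is bounded from $\mathcal H^k$ to $\mathcal H^{k+2}$, for all $k\in\mathbb Z$. Duhamel's formula gives $\|\operatorname{ad}_G^le^{itR}\|\lesssim\langle t\rangle^l$. By Fourier inversion, $\operatorname{ad}_G^l\tilde f(R)$ is bounded on $L^2$ for $\tilde f\in C_c^\infty$. Finally, write $f(P_\lambda)=R^k\tilde f(R)R^k$ and apply the Leibniz rule. ∎

Fatness supplies enough adapted symbols.

**Lemma 3.** *Each $\rho_0=(q_0,\xi_0)$ with $\xi_0\ne0$ has a neighbourhood $U_0$ with the following properties.*

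1. *Every real $a\in C_c^\infty(U_0)$ agrees on $\Sigma$ with an adapted $a^\sharp\in C_c^\infty(U_0)$, depending linearly and continuously on $a$.*
2. *There are adapted symbols with arbitrarily small support that equal $1$ near $\rho_0$.*
3. *There are real $g_q,e^q_{jk}\in C_c^\infty(U_0)$, for $j,k\le r$, depending smoothly on $q$ near $q_0$, such that*
$$g_q|_{T_q^*M}=0,\qquad\{p_j,g_q\}=\sum_ke_{jk}^qp_k,\qquad e_{jk}^{q_0}(\rho_0)=\tfrac12\delta_{jk}.$$

*Proof.* We work where $X_1,\dots,X_r$ is an orthonormal frame. In (3) it suffices to construct the functions near $\rho_0$. Multiplying $g_q$ by a cutoff from (2) then preserves all the conditions, because $g_{q_0}(\rho_0)=0$.

Suppose $\rho_0\notin\Sigma$. Choose $U_0$ disjoint from $\Sigma$, so that (1) and (2) are trivial. Choose $z\in C^\infty(M)$ with $X_jz(q_0)=p_j(\rho_0)/2$, and set
$$g_q=z-z(q),\qquad e_{jk}=\tfrac12\delta_{jk}+\frac{(X_jz-p_j/2)\,p_k}{\sum_lp_l^2}.$$

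Now suppose $\rho_0\in\Sigma$. By fatness, $\Omega_{jk}=\{p_j,p_k\}$ is invertible on a neighbourhood $U_0$. For a function $a$ on $U_0$ define
$$c_k=\sum_l(\Omega^{-1})_{kl}\{p_l,a\},\qquad a^\sharp=a-\sum_kc_kp_k.$$
This is the correction used to define the Dirac bracket. It satisfies
$$\{p_j,a^\sharp\}=-\sum_k\{p_j,c_k\}\,p_k,\tag{5}$$
which proves (1).

Let $w_i$ be coordinates centred at $\rho_0$. The function $\sum(w_i^\sharp)^2+\sum p_k^2$ is adapted and has an isolated zero at $\rho_0$. Composing it with a narrow cutoff proves (2).

For (3), choose $z\in C^\infty(M)$ with $z(q_0)=0$ and $dz(q_0)=\xi_0$. The antisymmetric part of $X_jX_lz(q_0)$ is $\Omega_{jl}(\rho_0)/2$. Adding a quadratic function to $z$, we make the symmetric part zero.

Subtracting from $z$ an affine function of the coordinates gives a smooth family $z_q$ with $z_{q_0}=z$, $z_q(q)=0$ and $X_lz_q(q)=0$. Put $g_q=z_q^\sharp$. The corresponding $c_k$ vanish on $T_q^*M$, and hence so does $g_q$. For $q=q_0$, at the point $\rho_0$,
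$$-\{p_j,c_k\}=-\sum_l(\Omega^{-1})_{kl}X_jX_lz=-\tfrac12\sum_l(\Omega^{-1})_{kl}\Omega_{jl}=\tfrac12\delta_{jk}.$$
Together with (5), this proves (3). ∎

## 4. The propagation estimate

The next lemma is a finite-time form of the minimal velocity estimate of Hunziker, Sigal and Soffer [HSS].

**Lemma 4.** *Let $B,G$ be bounded self-adjoint operators, $K_1,K_2$ bounded operators, $u(t)=e^{-itB}u$, and $s\ge1$. Fix $\theta\in\mathbb R$. Suppose that for all $l\ge0$ and $i=1,2$,*
$$\|\operatorname{ad}_G^lB\|+\|\operatorname{ad}_G^lK_i\|+\|G^lu\|\le C_l,\qquad\sup_{0\le t\le s}\|K_iu(t)\|\le C_ls^{-l},$$
*and that $\dot G:=i[B,G]\ge\theta-K_1^*K_1-K_2^*K_2$. Then for every $\eta>0$,*
$$\|\mathbf 1_{(-\infty,\,\theta t-\eta s]}(G)\,u(t)\|\lesssim s^{-N}\qquad(0\le t\le s).$$
*The constant depends only on $N,\eta,\theta$ and the $C_l$.*

*Proof.* Put $G_t=(G-\theta t)/s$. Suppose $\phi'\in C_c^\infty$ and all $\operatorname{ad}_G^lT$ are bounded. Fourier inversion and Taylor expansion of $e^{i\varrho G/s}Te^{-i\varrho G/s}$ in $\varrho$ give
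$$\phi(G_t)T=\sum_{l<N}\frac{s^{-l}}{l!}\operatorname{ad}_G^l(T)\,\phi^{(l)}(G_t)+O(s^{-N}).\tag{6}$$

Choose real $b,\tilde b\in C_c^\infty((-\eta,-\eta/2))$ with $\int b^2=1$ and $\tilde b=1$ near $\operatorname{supp}b$. Set $\phi(y)=\int_y^\infty b^2$. Below, these functions are evaluated at $G_t$, and $v=u(t)$.

If $b_1$ is smooth and supported in $\operatorname{supp}b$, then (6) gives $(1-\tilde b)Tb_1=O(s^{-N})$. Hence
$$|\langle Tb_1v,v\rangle|\lesssim\|\tilde bv\|^2+s^{-N}.$$
Use (6) to expand $i[B,\phi]$, whose leading term is $-s^{-1}\dot Gb^2$, and then to replace $\dot Gb^2$ by $b\dot Gb$. The error terms have the form just estimated, with a factor $s^{-2}$ or smaller. Thus
$$\frac d{dt}\langle\phi v,v\rangle\le-s^{-1}\langle(\dot G-\theta)bv,bv\rangle+Cs^{-2}\|\tilde bv\|^2+Cs^{-N}.$$
The first term is at most $s^{-1}\sum\|K_ibv\|^2$. By (6) and the hypothesis on $K_iu(t)$, we have $\|K_ibv\|\lesssim s^{-1}\|\tilde bv\|+s^{-N}$.

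At $t=0$ the bounds on $G^lu$ give $\langle\phi u,u\rangle=O(s^{-N})$. Integrating in $t$, we find that $\mathcal M(\eta)=\sup_{t\le s}\|\mathbf 1_{G_t\le-\eta}u(t)\|^2$ satisfies
$$\mathcal M(\eta)\lesssim s^{-1}\mathcal M(\eta/2)+s^{-N}.$$
Iterating this inequality proves the lemma. ∎

**Proposition 5.** *Let $A,A'\in\Psi$, with $\operatorname{WF}(A)$ disjoint from the zero section. Let $f\in C_c^\infty((1/4,4))$, and put*
$$u(\tau)=e^{-i\tau P_\lambda}f(P_\lambda)A\delta_q.$$
*There is $c>0$ such that, for all $N$,*
$$|\langle u(\tau),A'\delta_q\rangle|\lesssim W^2\langle\tau\rangle^{-N}\qquad(|\tau|\le c/h),\tag{7}$$
$$\big\|\,|\cdot-q|^Nu(\tau)\big\|\lesssim W\,\big(h(\mu+|\tau|)\big)^N\qquad(\tau\in\mathbb R).\tag{8}$$

*Proof.* It suffices to prove both bounds with $\overline W$ in place of $W$. The powers of $\omega$ are recovered by taking geometric means with the bounds from Lemma 1, using Cauchy–Schwarz for (8). Lemma 1 also gives both estimates when $h$ is bounded below, so we take $h$ small.

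By a finite partition of unity, we may assume that $\operatorname{WF}(A)$ lies in a small neighbourhood of a point $\rho_0$. Let $U\Subset U_0$ be a neighbourhood of $\rho_0$, to be fixed in Step 2. Choose an adapted $\chi\in C_c^\infty(U)$ equal to $1$ near $\rho_0$, and $\chi_1\in C_c^\infty(U;[0,1])$ equal to $1$ near $\operatorname{supp}\chi$. We may assume $\chi=1$ near $\operatorname{WF}(A)$. Let $Y,Z$ be self-adjoint quantizations of $\chi,\chi_1$, so that
$$(1-Y)A=O(h^\infty),\qquad(1-Z)Y=O(h^\infty).$$

Let $\Phi=f_1(P_\lambda)$, where $f_1\in C_c^\infty((1/4,4);[0,1])$ equals $1$ on $\operatorname{supp}f$. Let $B=\beta(P_\lambda)$, where $\beta\in C_c^\infty(\mathbb R)$ is real and $\beta(y)=y$ on $[1/4,4]$. Then $u(\tau)=e^{-i\tau B}u(0)$.

**Step 1: confinement.** Put $G_0=(Y-1)/h$. Since $G_0^lA\in\Psi$, Lemmas 1 and 2 give $\|G_0^lu(0)\|\lesssim\overline W$ for all $l$. They also give $\|[B,G_0]\|\le C_1$ for some constant $C_1$.

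Apply Lemma 4 to $\pm B$, $G_0$ and $u(0)/\overline W$, with
$$K_i=0,\qquad\theta=-C_1,\qquad\eta=1,\qquad s=c/h,\qquad c=\frac1{2(C_1+1)}.$$
We obtain $\|\mathbf 1_{Y\le1/2}u(\tau)\|\lesssim h^N\overline W$ for $|\tau|\le c/h$. Consequently, in $L^2$,
$$u(\tau)=Yv(\tau)+O(h^N\overline W),\qquad\|v(\tau)\|\lesssim\overline W.\tag{9}$$
In particular, $\|(1-Z)u(\tau)\|\lesssim h^N\overline W$.

**Step 2: proof of (7).** Let $\pi:T^*M\to M$ be the projection. If $q\notin\pi(U)$, or if $\lambda$ is bounded, then $\|u(\tau)\|\lesssim h^N\overline W$ and (7) follows. So assume $q\in\pi(U)$ and $\lambda$ is large.

Let $hG$ be a self-adjoint quantization of $g_q$. By Lemma 3,
$$i[X_j,G]=\sum_k\operatorname{Op}_h(e^q_{jk})X_k\mod\Psi.$$
Put $R=i[P_\lambda,G]-P_\lambda\in\lambda^{-1}\mathcal D^2$. Then
$$RZ=\lambda^{-1}\sum_{j,k\le r}X_j^*\operatorname{Op}_h\big((e^q_{jk}+e^q_{kj}-\delta_{jk})\chi_1\big)X_k\mod\lambda^{-1}(\mathcal D^1+h\mathcal D^2).$$
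Since $\|X_j\Phi\|\le2\mu$, it follows that
$$\|\Phi RZ\Phi\|\le C_0\max_{j,k}\sup_U|e^q_{jk}-\tfrac12\delta_{jk}|+O(h^{1/2}+\mu^{-1}),$$
with $C_0$ independent of $U$. Fix $U$ so small that the first term is at most $1/16$ for all $q\in\pi(U)$. Then $\|\Phi RZ\Phi\|\le1/8$ for small $h$ and large $\lambda$.

Because $B\Phi=P_\lambda\Phi$,
$$\Phi\,i[B,G]\,\Phi=\Phi P_\lambda\Phi+\Phi RZ\Phi+\Phi R(1-Z)\Phi.$$
Here $\Phi P_\lambda\Phi\ge\Phi^2/4$, and both $\Phi R$ and $[B,G]$ are uniformly bounded. Hence, for all $v$,
$$\langle i[B,G]v,v\rangle\ge\tfrac18\|v\|^2-C\|v\|\big(\|(1-\Phi)v\|+\|(1-Z)v\|\big).$$
Thus $i[B,G]\ge\frac1{16}-K_1^2-K_2^2$, with $K_1=C'(1-\Phi)$ and $K_2=C'(1-Z)$.

We have $K_1u(t)=0$, and $K_2u(t)$ is controlled by Step 1. Since $g_q$ vanishes on $T_q^*M$, Lemma 1(1), Lemma 1(3) and Lemma 2 give
$$\|G^lu(0)\|+\|G^l\Phi A'\delta_q\|\lesssim\overline W\quad\text{for all }l.\tag{10}$$
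For $1\le\tau\le c/h$, apply Lemma 4 with $s=\tau$, $\theta=1/16$ and $\eta=1/32$. It gives the first of the following bounds, and (10) gives the second:
$$\|\mathbf 1_{G\le\tau/32}u(\tau)\|\lesssim\overline W\tau^{-N},\qquad\|\mathbf 1_{G>\tau/32}\Phi A'\delta_q\|\lesssim\overline W\tau^{-N}.$$
Since $\langle u(\tau),A'\delta_q\rangle=\langle u(\tau),\Phi A'\delta_q\rangle$, these imply (7). For $\tau\le-1$, use $(-B,-G)$. For $|\tau|\le1$, use Lemma 1.

**Step 3: proof of (8).** We may assume $|\tau|\le c/h$, since $M$ has finite diameter. Let $x$ be a coordinate of the embedding of $M$, minus its value at $q$, and put $J=xZ$. By (9), $x^Nu(\tau)=J^Nu(\tau)+O(h^N\overline W)$.

By Lemma 3(1) and (4), $J-V\in h\mathcal D^1$ for some adapted $V$. Since $[V,h^i\mathcal D^i]\subset h^{i+1}\mathcal D^i$, induction gives
$$J^l=\sum_{i\le l}T_{l,i}V^{l-i},\qquad V^l=\sum_{i\le l}T'_{l,i}J^{l-i},\qquad T_{l,i},T'_{l,i}\in h^i\mathcal D^i.\tag{11}$$
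The second identity, Lemma 1 and (3) yield
$$\|V^lA\delta_q\|_{-2d-l}\lesssim(h\mu)^l\,\overline W.$$
By Lemma 2 and Duhamel's formula, $\operatorname{ad}_V^i\big(\Phi e^{-i\tau B}f(P_\lambda)\big)$ has norm $O((h\langle\tau\rangle)^i)$ from $\mathcal H^{-k}$ to $\mathcal H^k$, for every $k$. Commuting $V^l$ through this operator gives
$$\|V^lu(\tau)\|_k\lesssim\big(h(\mu+|\tau|)\big)^l\,\overline W.$$
The first identity in (11) and (3) now prove (8). ∎

### Frequency decomposition

Fix $\chi_0\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put $S_h=\chi_0(h^2\Delta)\in\Psi$. Set $A_h=S_h-S_{2h}$ for $h\le1/2$, and $A_h=S_1$ otherwise. Then $\operatorname{WF}(A_h)$ misses the zero section.

From now on, fix a real $f\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$. For $j\ge0$, put
$$u_j=f(P_\lambda)A_{2^{-j}}\delta_q,$$
and let $W_j$ be the value of $W$ at $h=2^{-j}$. Then
$$\sum_ju_j=f(P_\lambda)\delta_q,\qquad\|u_j\|\lesssim W_j,\qquad\sum_jW_j\lesssim\mu^{Q/2}.$$

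By (7), applied with $f^2$, the spectral measure of $u_j$ has Fourier transform $O(W_j^2\langle\tau\rangle^{-N})$ for $|\tau|\le c2^j$. Majorize $\mathbf 1_{[0,1]}$ by a nonnegative Schwartz function with Fourier support in $[-c,c]$, and rescale. This gives
$$\|\mathbf 1_I(P_\lambda)u_j\|^2\lesssim2^{-j}W_j^2\quad\text{for every interval $I$ of length }2^{-j}.\tag{12}$$

## 5. Proof of Theorem A

The volume count below follows the idea of Hebisch [He], with (8) and (12) in place of explicit formulas on the group.

In coordinates at $q$, a unit-speed horizontal curve from $q$ satisfies $|x|+|z|\lesssim t$, and hence $|\dot z|\lesssim t$. It follows that
$$\operatorname{vol}\{q':\operatorname{dist}(q',q)\le R,\ |q'-q|\le\varrho\}\lesssim\min(R,\varrho)^rR^{2m}.\tag{13}$$
Put $w=1+\mu\operatorname{dist}(\cdot,q)$.

**Lemma 6.** *Let $L\ge1$, $\|F\|_{L^2}=1$ and $\operatorname{supp}\hat F\subset[-L,L]$. For $0<\varepsilon<1$,*
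$$\int_Mw^\varepsilon\,|(Ff)(P_\lambda)\delta_q|\lesssim_\varepsilon L^{d/2+C\varepsilon},$$
*where $C$ depends only on $d$.*

*Proof.* Write $K=(Ff)(P_\lambda)\delta_q=\sum_jK_j$, with $K_j=F(P_\lambda)u_j$. Let $\mathcal B$ be the Carnot–Carathéodory ball of radius $L^{1+\varepsilon}/\mu$ about $q$.

Bernstein's inequality gives $\|Ff\|_{C^{N+1}}\lesssim L^{N+2}$. By (F3) and Cauchy–Schwarz,
$$\int_{M\setminus\mathcal B}w|K|\lesssim L^{N+2}L^{(1+\varepsilon)(1-N+Q/2)}\lesssim1$$
for large $N$. On $\mathcal B$ we have $w^\varepsilon\lesssim L^{2\varepsilon}$, so it remains to estimate $\int_{\mathcal B}|K|$.

With $h=2^{-j}$, let
$$\mathcal B_j=\mathcal B\cap\{|\cdot-q|\le L^\varepsilon h(\mu+L)\}.$$
Fourier inversion, (8) and $\|\hat F\|_{L^1}\lesssim L^{1/2}$ give $\|K_j\|_{L^2(\mathcal B\setminus\mathcal B_j)}\lesssim L^{1/2-\varepsilon N}W_j$. Therefore, for large $N$,
$$\sum_j\int_{\mathcal B\setminus\mathcal B_j}|K_j|\lesssim(L^{1+\varepsilon}/\mu)^{Q/2}L^{1/2-\varepsilon N}\mu^{Q/2}\lesssim1.$$

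Next partition $\mathbb R$ into intervals $I$ of length $h$. On each of them,
$$h\sup_I|F|^2\le\int_I|F|^2+2h\int_I|FF'|.$$
By (12), it follows that
$$\|K_j\|^2\lesssim(1+hL)W_j^2.$$
We use $\int_{\mathcal B_j}|K_j|\le\operatorname{vol}(\mathcal B_j)^{1/2}\|K_j\|$ in two cases. In each, $k$ runs through a geometric sequence of ratio $1/2$.

*Case $L\le\mu$.* Put $k=h\mu^2$. Since $(1+hL)\omega\le2$, we have $\|K_j\|^2\lesssim\mu^Qk^{-m}$. By (13),
$$\operatorname{vol}(\mathcal B_j)\lesssim L^{\varepsilon Q}\mu^{-Q}\min(k,L)^rL^{2m}.$$
As $0<m<r$,
$$\sum_j\int_{\mathcal B_j}|K_j|\lesssim L^{\varepsilon Q/2+m}\sum_k\min(k,L)^{r/2}k^{-m/2}\lesssim L^{\varepsilon Q/2+d/2}.$$

*Case $L>\mu$.* Put $k=hL\le L$. Then
$$\|K_j\|^2\lesssim L^dk^{-m}(1+k),\qquad\operatorname{vol}(\mathcal B_j)\lesssim L^{\varepsilon d}\min(k,1)^d.$$
The terms with $k\le1$ sum geometrically. There are $O(1+\log L)$ other terms, each $O(L^{(1+\varepsilon)d/2})$ because $m\ge1$. ∎

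Now let $F\in H^s$ be supported in $[1/2,2]$, with $s>d/2$. Decompose $F=\sum_LF_L$ over dyadic $L\ge1$, with $\operatorname{supp}\hat F_L\subset[-L,L]$ and $\|F_L\|_{L^2}\lesssim L^{-s}\|F\|_{H^s}$. Since $F=fF$, Lemma 6 with small $\varepsilon$ gives
$$\sup_q\int_M(1+\sqrt\lambda\operatorname{dist}(\cdot,q))^\varepsilon\,|F(P/\lambda)\delta_q|\lesssim\|F\|_{H^s}.\tag{14}$$
This also holds for $0<\lambda<1$, where only a fixed finite set of eigenfunctions occurs. Part (1) follows.

For (2), the hypothesis is independent of the choice of $\eta$. Split $F(y)(1-e^{-ty})$ smoothly into dyadic pieces at $y\sim\lambda$. After rescaling, each piece has $H^s$ norm $O(\min(1,t\lambda))$. By (14), the integral in (F4) is bounded by a constant times
$$\sum_{\lambda\in2^{\mathbb Z}}\min(1,t\lambda)(1+\sqrt{t\lambda})^{-\varepsilon}\lesssim1.$$
This proves weak type $(1,1)$. Interpolation and duality give the $L^p$ bounds.

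For (3), choose $d/2<s<\alpha+1/2$. The rescaled dyadic pieces of $(1-y)_+^\alpha-e^{-y}$ have summable $H^s$ norms. Apply (1) and the $L^1$ contractivity of the heat semigroup, then duality and interpolation. ∎

## 6. Proof of Theorem B

### Smooth functions of $P$

The next lemma uses rescaling to the nilpotent approximation, as in [Ba, CdV]. We need its quantitative dependence on $F$.

**Lemma 7.** *There is a Schwartz seminorm $\|\cdot\|_*$ such that, for $F\in\mathcal S(\mathbb R)$,*
$$F(P_\lambda)(q,q)=\sum_{l=0}^1\frac{a_l(q)\lambda^{Q/2-l}}{\Gamma(Q/2-l)}\int_0^\infty F(y)y^{Q/2-l-1}dy+O(\lambda^{Q/2-2}\|F\|_*).$$

*Proof.* The seminorm may change from line to line. For even $\phi\in\mathcal S$, put
$$\Theta(\varepsilon,\phi)=|\varepsilon|^Q\phi(\varepsilon\sqrt P)(q,q).$$
By Lemma 1(1), $|\Theta(\varepsilon,\phi)|\lesssim\|\phi\|_*$ for $0<|\varepsilon|\le1$.

In coordinates at $q$, pull back a local orthonormal frame by $(x,z)\mapsto(\varepsilon x,\varepsilon^2z)$ and multiply it by $\varepsilon$. The resulting fields are smooth in $\varepsilon\in[-\varepsilon_0,\varepsilon_0]$. Together with their first brackets, they span on the unit cube.

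Cut these fields off, and add coordinate fields cut off away from $0$. This gives a family $P^\varepsilon$ on a torus which satisfies (F2) and agrees near $0$ with the pullback of $\varepsilon^2P$. By finite propagation speed, there is $t_0>0$ such that
$$\Theta(\varepsilon,\phi)=\phi(\sqrt{P^\varepsilon})(0,0)\qquad\text{if }\operatorname{supp}\hat\phi\subset[-t_0,t_0].\tag{15}$$

We claim that the right side is $C^4$ in $\varepsilon$, with norm $O(\|\phi\|_*)$. By (F2) and the resolvent identity, $v_\varepsilon=(1+P^\varepsilon)^{-K}\delta_0$ is $C^4$ with values in any prescribed Sobolev space, once $K$ is large. The group $e^{itP^\varepsilon}$ commutes with $P^\varepsilon$, so it maps $H^{2k}$ to $H^{\gamma k}$ uniformly. By Duhamel's formula, each of its $\varepsilon$-derivatives maps a sufficiently high Sobolev space to $L^2$, with polynomial growth in $t$. The claim follows from
$$\phi(\sqrt{P^\varepsilon})(0,0)=\frac1{2\pi}\int\hat F_K(t)\langle e^{itP^\varepsilon}v_\varepsilon,v_\varepsilon\rangle\,dt,$$
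where $F_K$ is a Schwartz extension of $(1+y)^{2K}\phi(\sqrt y)$ depending continuously on $\phi$.

The left side of (15) is even in $\varepsilon$. Hence
$$\Theta(\varepsilon,\phi)=c_0(\phi)+\varepsilon^2c_1(\phi)+O(\varepsilon^4\|\phi\|_*),\qquad|c_l(\phi)|\lesssim\|\phi\|_*.\tag{16}$$

Suppose instead that $\operatorname{supp}\hat\phi\subset[-Tt_0,Tt_0]$ with $T\ge1$. Then (16) holds for $0<\varepsilon\le1$, with constants polynomial in $T$. For $\varepsilon T\le\varepsilon_0$ this follows from
$$\Theta(\varepsilon,\phi)=T^{-Q}\Theta(\varepsilon T,\phi(\cdot/T)).$$
For $\varepsilon T>\varepsilon_0$ it follows from $|\Theta|\lesssim\|\phi\|_*$. A dyadic decomposition of $\hat\phi$ now extends (16) to all even Schwartz functions.

The same scaling identity shows that $c_l$ is an even homogeneous distribution of degree $Q-2l-1>0$. It is therefore a multiple of $|y|^{Q-2l-1}$. Taking $\phi(y)=e^{-y^2}$ and comparing with (1) identifies the multiple. Finally, put $\phi(y)=F(y^2)$ and $\varepsilon=1/\mu$. ∎

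### The main term

Define measures $\nu_j$ and $\nu=\sum_j\nu_j$ on $\mathbb R$ by
$$\nu_j(F)=\sum_{\max(i,k)=j}\langle F(P_\lambda-1)u_i,u_k\rangle.$$
Apply (7) with $f^2$, $A=A_h$, and $A'=S_h$ or $S_{2h}$. This gives
$$|\hat\nu_j(\tau)|\lesssim W_j^2\langle\tau\rangle^{-N}\qquad(|\tau|\le c2^j).\tag{17}$$

Let $E(y)=|y|^\alpha\mathbf 1_{y\le0}$, with $E=\mathbf 1_{y\le0}$ when $\alpha=0$. Then
$$e_\alpha(\lambda,q)=\nu(E)+F_0(P_\lambda)(q,q),$$
where $F_0\in C_c^\infty(\mathbb R)$ equals $(1-f(y)^2)E(y-1)$ for $y\ge0$.

Choose a real Schwartz function $\vartheta$ whose Fourier transform equals $1$ near $0$ and is supported in $[-c,c]$. Put $E_T=E*(T\vartheta(T\cdot))$. By homogeneity and the vanishing moments of $\vartheta$,
$$|E(y)-E_T(y)|\lesssim T^{-\alpha}\langle Ty\rangle^{-N}.\tag{18}$$

Take $T=\lambda^\epsilon$ with a small $\epsilon\in(0,1/4)$. If $2^j<T$, then $\|u_j\|=O(\lambda^{-N})$ by Lemma 1(2). If $2^j\ge T$, the Fourier transform of $E_{2^j}-E_T$ is bounded and supported in $c'T\le|\tau|\le c2^j$, for some $c'>0$. So (17) gives
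$$\sum_j\nu_j(E_{2^j})=\nu(E_T)+O(\lambda^{-N}).$$

Apply Lemma 7 to $F_0(y)+f(y)^2E_T(y-1)$. Its seminorm is $O(T^K)$ for a fixed $K$, and we choose $\epsilon$ with $\epsilon K\le1-\alpha$. The error is then $O(\lambda^{Q/2-1-\alpha})=O(\mathcal R)$.

In the two integrals of Lemma 7, replacing $E_T$ by $E$ costs $O(T^{-N})$, since both are paired with fixed test functions. The resulting beta integrals give the main terms of Theorem B. It remains to prove
$$\nu(E)-\sum_j\nu_j(E_{2^j})=O(\mathcal R).\tag{19}$$

### The remainder

Put
$$b_j=2^{-j/2}W_j=\mu^{r/2}\,2^{j(m-1)/2}\min\{1,\ 2^j/\mu,\ \mu^2/2^j\}^d.$$
By (12), $\|\langle2^j(P_\lambda-1)\rangle^{-1}u_k\|\lesssim b_k$ for $k\le j$. By (18) and Cauchy–Schwarz, the left side of (19) is at most a constant times
$$\sum_j2^{-j\alpha}\,b_j\sum_{k\le j}b_k.$$

If $m\ge2$, then $m-1-\alpha>0$. The sum is dominated by $2^j\sim\lambda$, and is $O(\lambda^{Q/2-1-\alpha})$.

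If $m=1$ and $\alpha>0$, the sum is at most a constant times
$$\mu^r\Big(\sum_{2^j\le\mu}2^{-j\alpha}(2^j/\mu)^{2d}+\sum_{2^j>\mu}2^{-j\alpha}\big(1+\log(2^j/\mu)\big)\Big)\lesssim\mu^{r-\alpha}=\lambda^{(d-1-\alpha)/2}.$$

If $m=1$ and $\alpha=0$, this argument would lose $\log^2\lambda$. We use monotone majorants instead, an idea from Carneiro and Littmann's work on the weighted Hilbert inequality [CL].

Choose a Schwartz function $\zeta\ge0$ with Fourier support in $[-c,c]$ and $\int y\,\zeta(y)\,dy=1$. The last condition is arranged by translation and multiplication by a constant. Set
$$\psi_+(y)=\int_y^\infty t\,\zeta(t)\,dt,\qquad\psi_-(y)=1-\psi_+(-y).$$
For $y\le0$ we have $\psi_+(y)-1=\int_{-\infty}^y|t|\zeta(t)\,dt$. It follows that, for each real $y$ and either sign, the sequence
$$t_j=\pm\big(\psi_\pm(2^jy)-E(y)\big)$$
is nonnegative and nonincreasing.

For any such sequence, the matrix $(t_{\max(i,k)})$ is positive semidefinite, because
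$$t_{\max(i,k)}=t_\infty+\sum_j(t_j-t_{j+1})\mathbf 1_{i\le j}\mathbf 1_{k\le j}.$$
Applying this on each eigenspace of $P$ gives
$$\sum_j\nu_j\big(\psi_-(2^j\cdot)\big)\le\nu(E)\le\sum_j\nu_j\big(\psi_+(2^j\cdot)\big).$$

The functions $\psi_\pm-E_1$ are Schwartz, with Fourier support in $[-c,c]$. Also $E_{2^j}=E_1(2^j\cdot)$. By (17),
$$\big|\nu_j\big(\psi_\pm(2^j\cdot)-E_{2^j}\big)\big|\lesssim2^{-j}W_j^2=b_j^2.$$
Since $\sum_jb_j^2\lesssim\mu^r\log\lambda$, this proves (19) and Theorem B. ∎

## 7. Sharpness

The main term of Theorem B is continuous in $\lambda$. For $\alpha=0$, any uniform remainder bound must therefore dominate the eigenvalue multiplicities.

**Contact spheres.** On $S^{2n+1}\subset\mathbb C^{n+1}$, the spherical harmonics of bidegree $(a,b)$ have eigenvalue $(2a+n)(2b+n)-n^2$. Their dimension is comparable to $(a+b+1)(a+1)^{n-1}(b+1)^{n-1}$.

Let $k$ be odd. For each divisor $l$ of $k$, take $2a+n=nl$ and $2b+n=nk/l$. The eigenvalue $\lambda=n^2(k-1)$ then has multiplicity $\gtrsim k^{n-1}\sum_{l\mid k}l$. When $k$ is a product of the first odd primes, Mertens' theorem shows that this is $\gtrsim\lambda^n\log\log\lambda$. So the remainder is not $o(\lambda^{(d-1)/2}\log\log\lambda)$.

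The function $z_1^a$ has eigenvalue $2na$, and $\|z_1^a\|_{L^p}\asymp a^{-n/p}$. Hence the power of $\lambda$ in (2) is optimal for every $p$.

**Quaternionic spheres.** On $S^{4n+3}$ we have $m=3$ and $Q/2-1=2n+2$. The spherical harmonics of degree $l$ contain $\operatorname{Sym}^l\mathbb C^{2n+2}\otimes\operatorname{Sym}^l\mathbb C^2$. On this space $P$ acts by
$$l(l+4n+2)-l(l+2)=4nl.$$
Its dimension is comparable to $l^{2n+2}$, so the remainder $O(\lambda^{Q/2-1})$ is attained.
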